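# Growth rates of Coxeter groups are Perron numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the word growth rate and the geodesic growth rate of every finitely generated Coxeter system of exponential growth are Perron numbers. This settles, in every dimension, the conjecture of Kellerhals and Perren that growth rates of hyperbolic Coxeter groups are Perron numbers. For irreducible systems we also determine all dominant poles of both growth series, with arbitrary weights. The aperiodicity comes from pairs of elements whose inversion sets share exactly one root, the *witnesses* of Yau's work on cone types.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\mathcal R$ be its set of reduced words. Let $a_n$ and $r_n$ be the numbers of elements and of reduced words of length $n$. The *word* and *geodesic growth rates* are
$$\omega=\lim a_n^{1/n},\qquad \gamma=\lim r_n^{1/n}.$$
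Call $(W,S)$ *indefinite* if it is irreducible and neither finite nor affine. Then $\omega>1$ exactly when some irreducible component is indefinite. A *Perron number* is a real algebraic integer $\lambda>1$ whose other Galois conjugates all have modulus less than $\lambda$.

The Kellerhals–Perren conjecture, in its usual form (see [KP] and the statements in [KT2, BY]), asserts that $\omega$ is a Perron number when $W$ is a cocompact reflection group of $\mathbb H^n$.

### Previous results

The Perron property of $\omega$ was known in the following main cases.

- Cofinite reflection groups of $\mathbb H^2$ and $\mathbb H^3$, by Floyd [F], Parry [P] and Yukita [Yu].
- Cocompact reflection groups of $\mathbb H^4$ with at most six generators, by Kellerhals and Perren [KP].
- Systems with a two-dimensional Davis complex whose nerve has nonnegative Euler characteristic, and some further two-dimensional families, by Bredon and Yukita [BY].
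- Right-angled systems, and systems of rank at least three whose diagram has a spanning tree with all labels $\infty$, by Kolpakov and Talambutsa [KT1, KT2]. They also proved that $\gamma$ is Perron in these cases. For the second class they proved $\gamma>\omega$, except for free products of groups of order two.

For a general indefinite system, the estimate $a_n\asymp\omega^n$ follows from work of Yang [Yan] and Ciobanu–Genevois [CG]. It does not exclude further poles on the circle of convergence, which are the obstacle to the Perron property.

### New results

**Theorem A.** *Let $(W,S)$ be a Coxeter system of finite rank with $\omega>1$.*

1. *Both $\omega$ and $\gamma$ are Perron numbers.*
2. *We have $\gamma>\omega$ unless $(W,S)$ has exactly one infinite component and $m_{st}=\infty$ for all $s\ne t$ in that component. In that case $\gamma=\omega$.*

This applies to all cocompact and all cofinite hyperbolic reflection groups. The conjecture in [KP] also predicts the number of real poles of the growth series in $(0,1)$. We do not address that prediction.

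A *weight function* is a map $L:S\to(0,\infty)$ taking equal values on conjugate generators. It extends to $\mathcal R$ and to $W$ by summing over the letters of a reduced word.

**Theorem B.** *Let $(W,S)$ be indefinite, let $L$ be a weight function, and let $X$ be $W$ or $\mathcal R$. The series*
$$F(z)=\sum_{x\in X}e^{-zL(x)}$$
*has abscissa of convergence $h\in(0,\infty)$ and extends meromorphically to $\mathbb C$. Its poles on the line $\operatorname{Re}z=h$ are simple. They are exactly the points $h+i\theta$ with $\theta L(s)\in2\pi\mathbb Z$ for all $s\in S$. Consequently:*

1. *If the $L(s)$ are integers with greatest common divisor $1$, then $\lambda=e^h$ is a Perron number, and for some $A>0$ and $0<\nu<\lambda$,*
$$\#\{x\in X:L(x)=n\}=A\lambda^n+O(\nu^n).$$
2. *If some ratio $L(s)/L(t)$ is irrational, then $\#\{x\in X:L(x)\le R\}\sim Ae^{hR}$ for some $A>0$.*

### Method

Following Yau [Yau], call $y$ a *witness* of a root $\beta$ with respect to $x$ if the inversion sets satisfy
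$$\Phi(x)\cap\Phi(y)=\{\beta\}.$$
This condition was introduced in [PY] to detect the boundary walls of cone types. Yau's idea is to study the set of all witnesses as an intersection of half-spaces, and he proves that it has a least element.

We study the other end of this set. In indefinite type, suitable witness sets contain an entire half-space, uniformly for $x$ in another half-space (Proposition 4.1). For a witness pair, $x^{-1}s_\beta y$ is exactly one letter longer than $x^{-1}y$. These two facts give a local move that changes the length of a long element by one. A double count, modelled on Kesten's ratio theorem for self-avoiding walks [K], then excludes periodicity.

Section 3 contains variants of known facts on Zariski density [BdH], disjoint triples of half-spaces [CR], and strong separation and double skewering [CS]. We prove the forms that we need.

## 2. Walls and witnesses

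See [BB, H] for background. Let $V$ have basis $(\alpha_s)_{s\in S}$ and bilinear form $\langle\alpha_s,\alpha_t\rangle=-\cos(\pi/m_{st})$. Let $\Phi=\Phi^+\sqcup-\Phi^+$ be the root system. For $\alpha\in\Phi$ define the *half-space*
$$H(\alpha)=\{w\in W:w^{-1}\alpha<0\}.$$
Thus $H(\alpha)^c=H(-\alpha)$ and $gH(\alpha)=H(g\alpha)$. The partition $\{H(\alpha),H(-\alpha)\}$ is a *wall*, which we identify with its positive root. A wall *cuts* a set if it separates two of its elements. The inversion set $\Phi(w)$ consists of the $\ell(w)$ walls separating $1$ from $w$.

A product is *reduced* if the lengths of its factors add, and we then write it with dots, as in $x\cdot y$. We call $x$ a *prefix* of $w$, written $x\preceq w$, if $w=x\cdot y$ for some $y$. This is equivalent to $\Phi(x)\subseteq\Phi(w)$. The *cone type* of $x$ is
$$T(x)=\{y:xy\text{ is reduced}\}=\{y:\Phi(x^{-1})\cap\Phi(y)=\varnothing\}.$$

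We use the following standard facts.

- **(W1)** Each edge of the Cayley graph crosses exactly one wall. A path is geodesic if and only if it crosses no wall twice. In particular, half-spaces are convex.
- **(W2)** If $\alpha,\beta\in\Phi$ and $\langle\alpha,\beta\rangle\ge1$, then one of $H(\alpha),H(\beta)$ contains the other. This is the dominance criterion of [BH, §2]. Roots of opposite signs reduce to roots of equal sign by applying $s_\alpha$.
- **(W3)** The reduced words and the ShortLex normal forms are regular languages, and there are finitely many cone types ([BH]; [BB, §4.8]).

Let $\mathcal C$ be the finite set of conjugacy classes of reflections. The *class* of a root $\beta$ is the class of $s_\beta$, and $[\beta]\in\mathbb Z^{\mathcal C}$ denotes the corresponding basis vector. Put
$$\tau(w)=\sum_{\beta\in\Phi(w)}[\beta],\qquad \pi(x,y)=\sum_{\beta\in\Phi(x)\cap\Phi(y)}[\beta].$$
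The vector $\tau(w)$ counts by class the letters of any reduced word for $w$. The letter count of any other word for $w$ is at least $\tau(w)$. Inequalities between vectors are coordinatewise throughout. Counting the walls that separate $x$ from $y$ gives
$$\tau(x^{-1}y)=\tau(x)+\tau(y)-2\pi(x,y).\tag{1}$$

For $I\subseteq\mathcal C$, call $(x,y)$ an *$I$-witness pair for $\beta$* if $\beta$ is the unique root of $\Phi(x)\cap\Phi(y)$ with class in $I$. The case $I=\mathcal C$ is Yau's notion, and it suffices for Theorem A.

**Lemma 2.1.** *Let $\beta\in\Phi(x)\cap\Phi(y)$.*

(a) *We have $\pi(x,s_\beta y)\le\pi(x,y)-[\beta]$.*

(b) *If $(x,y)$ is an $I$-witness pair for $\beta$, then $\tau(x^{-1}s_\beta y)-\tau(x^{-1}y)$ agrees with $[\beta]$ in all coordinates from $I$.*

*Proof.* If the wall $\beta$ separates $u$ from $v$, then deleting the corresponding letter from a reduced word for $u^{-1}v$ gives a word for $u^{-1}s_\beta v$. Applying this to the pairs $(1,y)$ and $(x,s_\beta y)$ gives
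$$\tau(s_\beta y)\le\tau(y)-[\beta],\qquad \tau(x^{-1}y)\le\tau(x^{-1}s_\beta y)-[\beta].$$
With (1), these imply (a). Since $\tau(x^{-1}s_\beta y)\le\tau(x)+\tau(s_\beta y)$, they also imply
$$[\beta]\le\tau(x^{-1}s_\beta y)-\tau(x^{-1}y)\le2\pi(x,y)-[\beta].$$
For an $I$-witness pair the two bounds agree on $I$. ∎

## 3. Half-spaces in indefinite type

In Sections 3–5, $(W,S)$ is indefinite, so the form takes both positive and negative values. Let $\bar V$ be the quotient of $V$ by the radical. It has dimension at least two, and $W$ acts irreducibly on it [H, §6.3]. We use the same symbols for roots and their images in $\bar V$.

**Lemma 3.1.** *Only finitely many roots have their image in a given bounded subset of $\bar V$.*

*Proof.* The least eigenvalue of the Gram matrix is negative. By Perron–Frobenius it has an eigenvector with positive coordinates. After scaling, we obtain $\delta\in V$ with $\langle\delta,\alpha_s\rangle\le-1$ for all $s$.

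Let $\operatorname{ht}$ be the sum of coordinates in $V$. A positive root $\beta$ satisfies $1=\langle\beta,\beta\rangle\le\operatorname{ht}(\beta)^2$ and $\operatorname{ht}(\beta)\le|\langle\delta,\beta\rangle|$. For a reduced word $w=s_1\cdots s_n$, the vector
$$w\delta-\delta=\sum_{i=1}^n-2\langle\delta,\alpha_{s_i}\rangle\,s_1\cdots s_{i-1}\alpha_{s_i}$$
therefore has height at least $2n$. Taking $w=s_\beta$ gives $\ell(s_\beta)\le\langle\delta,\beta\rangle^2$. The right side depends only on the image of $\beta$ in $\bar V$. ∎

**Lemma 3.2.** *Every finite-index normal subgroup $W^\circ$ of $W$ acts irreducibly on $\bar V$. For any nonzero $\xi,v_1,\dots,v_r\in\bar V$, there is $w\in W$ with $\langle w\xi,v_i\rangle\ne0$ for all $i$.*

*Proof.* Since $\Phi$ is infinite, Lemma 3.1 gives roots with $\langle\alpha,\beta\rangle>1$. They span a plane of signature $(1,1)$. On this plane $s_\alpha s_\beta$ has determinant $1$ and trace $4\langle\alpha,\beta\rangle^2-2>2$, and it fixes the orthogonal complement pointwise. Hence some power of it lies in $W^\circ$ and has a simple eigenvalue greater than $1$, with an isotropic eigenvector.

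By Clifford's theorem, $\bar V=V_1\oplus\dots\oplus V_k$, where the $V_i$ are the isotypic components for $W^\circ$ and $W$ permutes them transitively. The eigenvector lies in one component, say $V_1$. That component is irreducible because the eigenvalue is simple.

Suppose $k\ge2$. Some $s\in S$ moves $V_1$, so the rank-one map $s-1$ is injective on $V_1$. Thus all the $V_i$ are isotropic lines, and $W^\circ$ acts on them by distinct characters $\chi_i$. Whenever $s\in S$ and $sV_i=V_j\ne V_i$, the unit vector $\alpha_s$ lies in $V_i+V_j$. Then $\langle V_i,V_j\rangle\ne0$, so $\chi_j=\chi_i^{-1}$. Transitivity forces $k=2$.

In a plane of signature $(1,1)$, vectors of norm $1$ satisfy $|\langle u,v\rangle|\ge1$, with equality only if $u=\pm v$. As $\langle\alpha_s,\alpha_t\rangle\in[-1,0]$, we get $\alpha_s=-\alpha_t$ in $\bar V$ for all $s\ne t$. This contradicts $\dim\bar V=2$. Hence $k=1$.

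For the second assertion, let $W^\circ$ be the identity component of $W$ in the Zariski topology induced from $GL(\bar V)$. It is normal of finite index, and it is an irreducible topological space. By the first assertion, each condition $\langle w\xi,v_i\rangle\ne0$ defines a nonempty open subset of $W^\circ$. These finitely many open sets have a common point. ∎

**Lemma 3.3.** *Let $\alpha,\beta\in\Phi$, let $0\ne v\in\bar V$, and let $\mathcal E$ be a finite set of walls. There is a positive root $\beta'\in W\beta$ such that $H(\beta')\subsetneq H(\alpha)$, $\langle\beta',v\rangle\ne0$, and no wall of $\mathcal E$ cuts $H(\beta')$.*

*Proof.* Add the wall of $\alpha$ to $\mathcal E$. The orbit $W\beta=-W\beta$ is infinite, since otherwise a finite-index normal subgroup would fix $\beta$. Fix a norm on $\bar V$. By Lemma 3.1 there are distinct positive roots $\beta_n\in W\beta$ with $\|\beta_n\|\to\infty$ and $\beta_n/\|\beta_n\|\to\xi\ne0$.

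Applying a fixed element of $W$ makes only finitely many $\beta_n$ negative, and we discard those. By Lemma 3.2 we may thus assume that neither $\xi$ nor $s_\alpha\xi$ is orthogonal to $v$ or to a root of $\mathcal E$. Applying $s_\alpha$ if necessary, we may also assume $\langle\xi,\alpha\rangle>0$.

For each wall of $\mathcal E$, choose its root $\eta$ with $\langle\xi,\eta\rangle>0$. For large $n$ we have $\langle\beta_n,\eta\rangle>1$, so $H(\beta_n)$ and $H(\eta)$ are nested by (W2). An inclusion $H(\eta)\subseteq H(\beta_n)$ puts $\beta_n$ in the inversion set of a fixed element of $H(\eta)$, so it holds for only finitely many $n$. Thus $H(\beta_n)\subsetneq H(\eta)$ for all large $n$. Take $\beta'=\beta_n$ with $n$ large. ∎

For half-spaces, write $H'\Subset H$ if $H'\subsetneq H$ and no wall cuts both $H'$ and $H^c$.

**Lemma 3.4.**

(a) *For any half-spaces $H,K$, there is $g\in W$ with $gK\subseteq H$.*

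(b) *Every half-space $H$ contains a half-space $H'\Subset H$ with $1\notin H'$.*

(c) *Every half-space contains two disjoint half-spaces, and $W$ has exponential growth.*

(d) *There is a finite set $Z\subset W$ such that for all $x,y\in W$, the product $xzy$ is reduced for some $z\in Z$.*

*Proof.* (a) This is contained in Lemma 3.3.

(b) By Lemma 3.3 we can choose a chain $H=H(\eta_1)\supset\dots\supset H(\eta_r)$ whose roots form a basis of $\bar V$. Indeed, at each step take $v\neq 0$ orthogonal to the roots already chosen. By Lemma 3.1, the set $\mathcal E$ of walls $\beta$ with $|\langle\beta,\eta_i\rangle|<1$ for all $i$ is finite. Choose a half-space $H'\subsetneq H(\eta_r)$ that does not contain $1$ and is not cut by $\mathcal E$. A wall cutting both $H'$ and $H^c$ would cut both $H(\eta_i)$ and $H(\eta_i)^c$ for every $i$. By (W2) it would lie in $\mathcal E$, a contradiction.

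(c) We first find three pairwise disjoint half-spaces $K_1,K_2,K_3$. If $m_{st}=\infty$ for all $s\ne t$, then $|S|\ge3$ and the $H(\alpha_s)$ are pairwise disjoint. Otherwise let $D=\langle s,t\rangle$ be finite with $s\ne t$, and choose a half-space $K$ cut by no wall of $D$. For $y\in K$, distinct elements of $Dy$ are separated by a wall of $D$. So the $|D|\ge4$ translates of $K$ under $D$ are pairwise disjoint.

By (a), any half-space contains a translate of $K_3^c\supseteq K_1\sqcup K_2$. By ping-pong, the reflections in the walls of the $K_i$ generate $C_2*C_2*C_2$, so the growth is exponential.

(d) We first show that every cone type $T(x)$ contains a half-space. Let $G$ be the finite set of products of at most $\ell(x)$ reflections $s_\beta$ with $\beta\in\Phi(x^{-1})$. Choose a half-space $K$ cut by none of the walls of the roots $g^{-1}\beta$, for $g\in G$ and $\beta\in\Phi(x^{-1})$. Take $y\in K$. Repeated use of Lemma 2.1(a) gives $g\in G$ with $\Phi(x^{-1})\cap\Phi(gy)=\varnothing$. No wall of $\Phi(x^{-1})$ cuts $gK$, so $gK\subseteq T(x)$.

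Now let $x,y$ be arbitrary. Choose half-spaces $H\subseteq T(x)$ and $K\subseteq T(y^{-1})$, neither containing $1$. Choose $z$ with $zK^c\subseteq H$. Since $1\notin H$, we have $z^{-1}\in K$, so $zy$ is reduced. Also $y\notin K$, because $y\in T(y^{-1})$ only if $y=1$. Thus $zy\in H\subseteq T(x)$, and $xzy$ is reduced.

For fixed $z$, whether $xzy$ is reduced depends only on $T(x)$ and $T(y^{-1})$. By (W3), finitely many $z$ suffice. ∎

**Lemma 3.5.** *There is $m\in W\setminus\{1\}$ with the following properties.*

- **(B1)** *If $um$ and $mv$ are reduced, then $umv$ is reduced.*
- **(B2)** *Every prefix $q$ of $u\cdot m\cdot v$ satisfies $u\preceq q$ or $q\preceq um$.*

*Proof.* Choose $H_3\Subset H_2\Subset H_1$ with $1\notin H_1$, and choose $m\in H_3$. Suppose that $um$ and $mv$ are reduced. Put $w=umv$ and $K_i=uH_i$. The walls of the $K_i$ separate $u$ from $um$. They therefore separate neither $1$ from $u$ nor $um$ from $w$. Hence
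$$1,u\in K_1^c,\qquad um,w\in K_3.$$
No wall cuts both $K_1^c$ and $K_3$. So the concatenation of geodesics through $1,u,um,w$ crosses no wall twice, which proves (B1).

Let $q\preceq w$. Suppose first that $q\in K_2$. Each wall of $\Phi(u)\subseteq\Phi(um)$ cuts $K_1^c$, so it does not separate $um$ from $q$. Thus $\Phi(u)\subseteq\Phi(q)$.

Suppose instead that $q\notin K_2$. Each wall of $\Phi(q)\subseteq\Phi(w)$ cuts $K_2^c$, so it does not separate $w$ from $um$. Thus $\Phi(q)\subseteq\Phi(um)$. ∎

Fix $m$ and $Z$ from now on.

## 4. Half-spaces of witnesses

**Proposition 4.1.** *For every nonempty $I\subseteq\mathcal C$, there are a positive root $\beta$ and disjoint half-spaces $H,K$ such that every $(x,y)\in H\times K$ is an $I$-witness pair for $\beta$.*

*Proof.* Take a root $\alpha$ with class in $I$. By Lemma 3.4, choose disjoint half-spaces $H_0,K_0\subseteq H(\alpha)$, and then $H\Subset H_0$ and $K\Subset K_0$. The set $\Omega=H_0^c\cap K_0^c$ is convex.

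For $o\in\Omega$, $x\in H$ and $y\in K$, let $\Pi(o)$ be the finite set of walls separating $o$ from both $x$ and $y$. Such a wall cuts $H_0^c$, which contains $o$ and $y$, so it does not cut $H$. Likewise it does not cut $K$. Hence $\Pi(o)$ is independent of the choice of $(x,y)\in H\times K$.

Choose $o_0\notin H(\alpha)$. Then $o_0\in\Omega$, and $\Pi(o_0)$ contains a wall with class in $I$.

A geodesic from $x$ to $y$ contains a vertex $o_1\in\Omega$. Otherwise one of its edges would go from $H_0$ to $K_0$. This would force $K_0=H_0^c$, although both lie in $H(\alpha)$. By (W1), $\Pi(o_1)=\varnothing$.

A geodesic from $o_0$ to $o_1$ stays in $\Omega$, and along it $\Pi$ changes by at most one wall at each step. So at some vertex $o$, the set $\Pi(o)$ has exactly one wall with class in $I$. The half-spaces $o^{-1}H$ and $o^{-1}K$ have the required property. ∎

A *switch* is a pair of reduced products
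$$p_0=m\cdot c_0\cdot m,\qquad p_1=m\cdot c_1\cdot m.$$
Its *increment* is $\tau(p_1)-\tau(p_0)$.

**Proposition 4.2.** *The increments of switches generate $\mathbb Z^{\mathcal C}$.*

*Proof.* Given a nonempty $I\subseteq\mathcal C$, take $\beta,H,K$ from Proposition 4.1. Both half-spaces lie in $H(\beta)$. Thus neither contains $1$, and $gK$ is disjoint from $H$ for both $g=1$ and $g=s_\beta$.

Choose $H'\Subset H$ and $K'\Subset K$. A half-space not containing $1$ is closed upwards under $\preceq$. So Lemma 3.4(d) provides $x_0\in H'$ and $y_0\in K'$ with reduced products
$$x=x_0\cdot m^{-1}\in H',\qquad y=y_0\cdot m\in K'.$$

For $g\in\{1,s_\beta\}$, concatenate geodesics through $x,x_0,gy_0,gy$. A wall separating $x$ from $x_0$ cuts $H'$. It therefore does not cut $H^c$, which contains $1$, $gy_0$ and $gy$. It does not separate $1$ from $x_0$ either, since $x_0\preceq x$. So the path does not cross it again.

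Symmetrically, a wall separating $gy_0$ from $gy$ cuts $gK'$. It does not cut $gK^c$, which contains $g$, $x_0$ and $x$, and it does not separate $g$ from $gy_0$. So it too is crossed only once. The path is therefore geodesic, which means that
$$x^{-1}gy=m\cdot(x_0^{-1}gy_0)\cdot m.$$

Thus $(x^{-1}y,\ x^{-1}s_\beta y)$ is a switch. By Lemma 2.1(b), its increment agrees with $[\beta]$ on $I$.

Apply this first to $I=\mathcal C$. Remove the class of the resulting root from $I$, and repeat until $I$ is empty. The increments obtained form a unitriangular matrix, so they are a basis of $\mathbb Z^{\mathcal C}$. ∎

## 5. Counting

Let $X$ be $W$ or $\mathcal R$. In $\mathcal R$, a reduced product means a concatenation that is a reduced word, and a prefix means an initial subword. Fix reduced words for $m$, for the elements of $Z$, and for the middle factors of switches. Then Lemma 3.4(d), (B1), (B2) and Proposition 4.2 also hold in $\mathcal R$. Here (B2) is automatic, because the prefixes of a word are totally ordered.

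In both cases reduced products are associative and cancellative, and $\ell$, $\tau$ and $L$ are additive on them. We treat the two cases together.

An *occurrence* of $p$ in $w$ is a factorization $w=q\cdot p\cdot r$. It is determined by either $q$ or $r$. Let $N_p(w)$ be the number of occurrences. By (B2), every prefix $q$ of $u\cdot m\cdot v$ satisfies
$$\ell(q)<\ell(u)\ \Rightarrow\ q\preceq um,\qquad\quad \ell(q)>\ell(um)\ \Rightarrow\ u\preceq q.\tag{2}$$

**Lemma 5.1.** *For each $D\ge0$, the number of prefixes $q$ of $u\cdot m\cdot v$ with $|\ell(q)-\ell(u)|\le D$ is bounded independently of $u$ and $v$.*

*Proof.* By (B2), either $q=u\cdot f$ or $q\cdot f=um$, where $\ell(f)\le D+\ell(m)$. In either case $f$ determines $q$. ∎

Fix a weight function $L$. We also write $L$ for the linear form on $\mathbb Z^{\mathcal C}$ with $L(\tau(w))=L(w)$. Since $X$ grows exponentially and $L$ is comparable to $\ell$, we have $0<h<\infty$.

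By (W3), the series $\sum_{w\in X}\mathbf t^{\tau(w)}$ is a quotient of integer polynomials whose denominator has constant term $1$. Hence $F$ extends meromorphically to $\mathbb C$. By Landau's theorem on Dirichlet series with nonnegative coefficients, $h$ is a pole.

For $\sigma\in(h,h+1]$ put $\mu(w)=e^{-\sigma L(w)}$. Constants implicit in $\ll$ are independent of $\sigma$, and $o(\cdot)$ refers to $\sigma\downarrow h$. Note that $F(\sigma)\to\infty$.

**Lemma 5.2.** *The pole at $h$ is simple.*

*Proof.* To each pair $(x,y)$ assign a product $w=x\cdot z\cdot m\cdot z'\cdot y$ with $z,z'\in Z$. The pair is determined by $w$, an occurrence of $m$ in $w$, and $z,z'$. Lemma 5.1 with $D=0$ gives $N_m(w)\ll\ell(w)+1$. Therefore
$$F(\sigma)^2\ll\sum_w(\ell(w)+1)\mu(w)\ll F(\sigma)-F'(\sigma).$$
If the pole has order $k$, then $2k\le k+1$. ∎

**Lemma 5.3.** *For every $p\in X$ and $j\ge0$,*
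$$\sum_{w:\,N_p(w)\le j}\mu(w)=o(F(\sigma)).$$

*Proof.* Fix a reduced product $P=m\cdot f\cdot p\cdot f'\cdot m$. For each $w$ with $N_p(w)\le j$ and each $0\le i\le\ell(w)$, choose a factorization $w=x\cdot y$ with $\ell(x)=i$. Then choose $z,z'\in Z$ giving a reduced product
$$w'=x\cdot z\cdot P\cdot z'\cdot y.$$

We claim that $N_P(w')$ is bounded independently of $(w,i)$. Put $x'=xzPz'$ and consider an occurrence $w'=q\cdot P\cdot r$.

- Suppose $\ell(qP)<\ell(x)$. Applying (2) to the last $m$ of this occurrence gives $qmfpf'\preceq x\preceq w$. This yields an occurrence of $p$ in $w$ with left factor $qmf$, which determines $q$. There are at most $j$ possibilities.
- Suppose $\ell(q)>\ell(x')$. Applying (2) to the first $m$ of this occurrence gives $x'\preceq qm$. So $y$, and hence $w$, ends in $p\cdot f'\cdot m\cdot r$. This occurrence of $p$ in $w$ determines $r$. Again there are at most $j$ possibilities.
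- Otherwise $|\ell(q)-\ell(xz)|\le\ell(P)+\max_{Z}\ell$. Lemma 5.1, applied to the first $m$ of the inserted $P$, bounds the number of such $q$.

This proves the claim. The pair $(w,i)$ is determined by $w'$, an occurrence of $P$ in $w'$, and $z,z'$. So the map $(w,i)\mapsto w'$ has fibres of bounded size. Since $L(w')-L(w)$ is also bounded,
$$\sum_{N_p(w)\le j}(\ell(w)+1)\mu(w)\le C\,F(\sigma)$$
for some $C$ independent of $\sigma$. For every $R>0$ it follows that
$$\sum_{N_p(w)\le j}\mu(w)\le\#\{w:\ell(w)\le R\}+\frac CR\,F(\sigma).$$
Divide by $F(\sigma)$, let $\sigma\downarrow h$, and then let $R\to\infty$. ∎

Now fix a switch $(p_0,p_1)$ with increment $d$, and write $N_k=N_{p_k}$ for $k=0,1$.

**Lemma 5.4.** *The product $up_0v$ is reduced if and only if $up_1v$ is reduced. There is $M\ge1$ such that, for all such $u,v$ and $k=0,1$,*
$$|N_k(up_0v)-N_k(up_1v)|\le M.$$

*Proof.* By two applications of (B1), $up_iv$ is reduced exactly when $um$ and $mv$ are reduced. This condition does not depend on $i$.

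Let $w=u\cdot m\cdot c_i\cdot m\cdot v$. The occurrences of $p_k$ in $um$ and in $mv$ give distinct occurrences in $w$. Conversely, let $w=q\cdot p_k\cdot r$.

- If $\ell(qp_k)<\ell(u)$, then $qp_k\preceq um$ by (2), so the occurrence comes from $um$.
- If $\ell(q)>\ell(up_i)$, then $umc_i\preceq q$ by (2), so the occurrence comes from $mv$.
- By Lemma 5.1, the remaining occurrences number at most a constant $M$.

Thus, for both values of $i$,
$$0\le N_k(up_iv)-N_k(um)-N_k(mv)\le M.$$
The stated bound follows. ∎

**Proposition 5.5.** *If $h+i\theta$ is a pole of $F$, then $\theta L(d)\in2\pi\mathbb Z$.*

*Proof.* For $n\in\mathbb Z^{\mathcal C}$ put $b(n)=\sum_{\tau(w)=n}\mu(w)$, and let $\rho=e^{-\sigma L(d)}$.

Consider the pairs $(u,v)$ such that $up_0v$ is reduced and $\tau(up_0v)=n$. They index the occurrences of $p_0$ in all $w$ with $\tau(w)=n$. By Lemma 5.4, they also index the occurrences of $p_1$ in all $w'$ with $\tau(w')=n+d$. Summing over these pairs and using Lemma 5.4 again,
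$$b(n+d)\ \ge\ \sum_{(u,v)}\frac{\mu(up_1v)}{N_1(up_1v)}\ \ge\ \rho\sum_{\tau(w)=n}\mu(w)\frac{N_0(w)}{N_1(w)+M}.$$
Interchanging $p_0$ and $p_1$ gives
$$b(n-d)\ \ge\ \rho^{-1}\sum_{\tau(w)=n}\mu(w)\frac{N_1(w)}{N_0(w)+M}.$$
Add these and apply the arithmetic–geometric mean inequality to each $w$. We obtain
$$\Delta(n):=b(n+d)+b(n-d)-2b(n)\ \ge\ -2\sum_{\tau(w)=n}\mu(w)\varepsilon(w),\tag{3}$$
where
$$\varepsilon(w)=1-\sqrt{\frac{N_0(w)}{N_0(w)+M}\cdot\frac{N_1(w)}{N_1(w)+M}}\ \in[0,1].$$

If both $N_0(w)$ and $N_1(w)$ exceed $j\geq 1$, then $\varepsilon(w)\le M/j$. Since $j$ is arbitrary, Lemma 5.3 gives $\sum_w\mu(w)\varepsilon(w)=o(F(\sigma))$.

The series $\sum_n\Delta(n)$ converges absolutely to zero, so its positive and negative parts have equal sums. By (3),
$$\sum_n|\Delta(n)|\le4\sum_w\mu(w)\varepsilon(w)=o(F(\sigma)).$$
On the other hand,
$$\sum_n\Delta(n)e^{-i\theta L(n)}=\bigl(2\cos(\theta L(d))-2\bigr)F(\sigma+i\theta).$$
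If $\theta L(d)\notin2\pi\mathbb Z$, then $F(\sigma+i\theta)=o(F(\sigma))$. By Lemma 5.2 this is $o(1/(\sigma-h))$, so $h+i\theta$ is not a pole. ∎

## 6. Proofs of the theorems

**Proof of Theorem B.** Let $h+i\theta$ be a pole. By Propositions 4.2 and 5.5, $\theta L(n)\in2\pi\mathbb Z$ for all $n\in\mathbb Z^{\mathcal C}$. Equivalently, $\theta L(s)\in2\pi\mathbb Z$ for all $s\in S$. Conversely, for such $\theta$ we have $F(z+i\theta)=F(z)$, so $h+i\theta$ is a simple pole by Lemma 5.2.

For (1), write $\sum_{x\in X}t^{L(x)}=P(t)/Q(t)$ with $P,Q\in\mathbb Z[t]$ and $Q(0)=1$. By Gauss's lemma we may take $P$ and $Q$ coprime. The weights have greatest common divisor $1$, so the only root of $Q$ in the disc $|t|\le1/\lambda$ is the simple root $1/\lambda$.

Thus $\lambda$ is a root of the monic integer polynomial $t^{\deg Q}Q(1/t)$, and all other roots of that polynomial have smaller modulus. So $\lambda$ is a Perron number. The asymptotic formula follows by partial fractions.

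For (2), the point $h$ is the only pole on the line $\operatorname{Re}z=h$. It is simple with positive residue, so the Wiener–Ikehara theorem gives the assertion. ∎

**Proof of Theorem A.** Let $W_1,\dots,W_k$ be the irreducible components, with growth rates $\omega_i$ and $\gamma_i$. Both rates are $0$ for a finite component and at least $1$ for an infinite one.

The word growth series of $W$ is the product of those of the components, so $\omega=\max_i\omega_i$. Say $\omega=\omega_1$. Affine groups grow polynomially, so $W_1$ is indefinite. By Theorem B with $L=\ell$, both $\omega=\omega_1$ and $\gamma_1$ are Perron numbers.

The reduced words of $W$ are the shuffles of reduced words of the components. Hence
$$r_n=\sum_{n_1+\dots+n_k=n}\binom{n}{n_1,\dots,n_k}\prod_i r_{n_i}(W_i).$$
Submultiplicativity gives $\gamma_i^n\le r_n(W_i)\le C_\epsilon(\gamma_i+\epsilon)^n$ for every $\epsilon>0$. It follows that $\gamma=\sum_i\gamma_i$.

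By (W3), each $\gamma_i$ is the spectral radius of a nonnegative integer matrix. So it is an algebraic integer whose conjugates have modulus at most $\gamma_i$. For any Galois automorphism $\phi$, therefore,
$$|\phi(\gamma)|\le\sum_i|\phi(\gamma_i)|\le\gamma.$$
Suppose that equality holds. Then $|\phi(\gamma_i)|=\gamma_i$ for all $i$, and the nonzero $\phi(\gamma_i)$ have a common argument. Since $\gamma_1$ is Perron, $\phi(\gamma_1)=\gamma_1$. Hence $\phi(\gamma)=\gamma$. This proves (1).

For (2), we have $\gamma\ge\gamma_1\ge\omega_1=\omega$. The first inequality is an equality exactly when all other components are finite. If all labels in $W_1$ are $\infty$, then reduced words in $W_1$ are unique and $\gamma_1=\omega_1$.

Otherwise $W_1$ has a finite standard dihedral subgroup, whose longest element has two reduced words. By Lemma 3.4(d), for each $j$ there is $p\in W_1$ with at least $2^j$ reduced words. Every $w$ with $N_p(w)\ge1$ then has at least $2^j$ reduced words.

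Let $F_W$ and $F_{\mathcal R}$ be the two series of $W_1$ for $L=\ell$, and suppose $\gamma_1=\omega_1$. Lemma 5.3 gives
$$F_{\mathcal R}(\sigma)\ge2^j(1-o(1))F_W(\sigma)\qquad(\sigma\downarrow\log\omega_1)$$
for every $j$. This is impossible, because both series have a simple pole at $\log\omega_1$. Hence $\gamma_1>\omega_1$. ∎

**Remark.** The hypothesis $\omega>1$ cannot be replaced by $\gamma>1$. The Cayley graph of type $\widetilde A_2$ is the hexagonal lattice. A path in it is geodesic exactly when it uses each of the three edge directions with a fixed orientation. For each choice of orientations, the vertices of the two colours have out-degrees $k$ and $3-k$ for some $0\le k\le 3$. Thus $\gamma=\sqrt2$, which is not a Perron number.
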